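\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{keylemma}[lemma]{Key Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{remarknonum}{Remark}
\newtheorem*{definitionnonum}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eu}{\mathrm{eu}}

\begin{document}

\title{How to Stabilize to Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of a connected manifold $U$ with some Euclidean space has a complete metric of positive Ricci curvature exactly when $\pi_1(U)$ is virtually nilpotent of finite rank. This determines the fundamental groups and the homotopy types of complete manifolds with positive, or non-negative, Ricci curvature.
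\end{abstract}

\maketitle

\section*{Introduction}

Milnor and Gromov proved that if $M$ is a complete $n$--manifold with $\Ric\geq 0$, then each finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent \cite{Mil}, \cite{Gro}. Kapovitch and Wilking went further: $\pi_1(M)$ has a nilpotent subgroup of finite index whose finitely generated subgroups need at most $n$ generators \cite{KW}. Recall that a group has \emph{rank} at most $e$ if each of its finitely generated subgroups is generated by $e$ elements. Thus $\pi_1(M)$ is virtually nilpotent of finite rank. It is natural to wonder whether, with no bound on the dimension, the Ricci curvature restricts the topology in any other way. Our main result says that it does not.

\begin{theoremlet}\label{main}
For a connected smooth manifold $U$ without boundary, the following are equivalent.
\begin{enumerate}
\item $\pi_1(U)$ is virtually nilpotent of finite rank.
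\item $U\times\R^k$ has a complete metric with $\Ric>0$ for all large $k$.
\item $U\times\R^k$ has a complete metric with $\Ric\geq 0$ for some $k$.
\end{enumerate}
The threshold for $k$ in (2) depends only on $\dim U$ and on the index, class, and rank of a nilpotent normal subgroup of finite index in $\pi_1(U)$.
\end{theoremlet}

\begin{remarknonum}
The manifold $U$ can be closed, or open of arbitrary topological type. Neither its homology nor its fundamental group has to be finitely generated.
\end{remarknonum}

Nothing of the sort holds for sectional curvature, since by the Soul Theorem a complete manifold with $\sec\geq0$ is homotopy equivalent to a closed one \cite{CG}.

Every countable, finite dimensional CW complex is homotopy equivalent to a manifold, and virtually nilpotent groups of finite rank are countable. So Theorem \ref{main} has the next two results as immediate consequences.

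\begin{theoremlet}\label{groups}
A group is the fundamental group of a complete manifold with $\Ric>0$ if and only if it is virtually nilpotent of finite rank. The same holds for $\Ric\geq0$.
\end{theoremlet}

\begin{theoremlet}\label{types}
A connected, countable, finite dimensional CW complex is homotopy equivalent to a complete manifold with $\Ric>0$ if and only if its fundamental group is virtually nilpotent of finite rank. The same holds for $\Ric\geq 0$.
\end{theoremlet}

Our value of $k$ is very large, and our manifolds are open. We therefore leave the following questions unanswered.

\begin{question}
If $U$ is simply connected, can $k$ be chosen independently of $\dim U$?
\end{question}

\begin{question}
Does every closed, simply connected manifold with positive scalar curvature admit positive Ricci curvature?
\end{question}

We turn to the earlier work that is closest to these theorems. Nash lifted positive Ricci curvature from the base of a bundle to its total space \cite{Nash}, and Searle and Wilhelm lifted it from an orbit space $M/G$ to $M$ \cite{SW}. Theorem \ref{main} grew out of asking what remains of such theorems when no curvature is given downstairs.

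The first complete manifolds with $\Ric>0$ and infinite fundamental group are due to Nabonnand \cite{Nab} and B\'erard-Bergery \cite{BB}. Wei realized the finitely generated torsion free nilpotent groups \cite{Wei}, and Wilking proved Theorem \ref{groups} for finitely generated groups \cite{Wilk}. Belegradek and Wei obtained statement (2) of Theorem \ref{main} for vector bundles over many bases with almost non-negative Ricci curvature \cite{BW}. Sha and Yang found examples of infinite topological type \cite{SY}.

Milnor conjectured that $\pi_1(M)$ is always finitely generated. Bru\`e, Naber, and Semola disproved this by realizing every subgroup of $\Q/\Z$ \cite{BNS}; see also \cite{WY}. They have also shown that the Fukaya--Yamaguchi conjecture on abelian subgroups of bounded index fails for $\Ric\geq0$; these examples are reviewed in \cite{Wie}. To the best of our knowledge, Theorem \ref{groups} was not known in general.

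The proof has two analytic ingredients. The first removes an arbitrary submanifold of codimension at least $3$ at the price of one tiny sphere factor (Key Lemma \ref{key}). Topologically this is a surgery of the kind used in \cite{SY} and \cite{And}. As in \cite{SW}, we gain curvature near the submanifold from a conformal factor that depends on the distance to it. Here the gain occurs in all directions, and it decays so slowly that it outweighs every error, whatever the geometry of the submanifold. In the same way, any bundle can be handled if its fiber is tiny enough. The point is that ``tiny'' always means smaller than a fixed negative power of the distance to a base point, and one large sphere pays for all of this shrinking, as in \cite{Wei}.

The second ingredient enlarges the fundamental group by a finite index. We join several copies of the manifold built so far, divide by a symmetry, and untwist the resulting end so that the process can be repeated. This scheme comes from \cite{BNS}. We untwist by changing the connection on a trivial bundle, which we find with the Chevalley--Warning theorem.

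Section \ref{notation} fixes our conventions. Section \ref{models} contains the model metrics, and Section \ref{drilling} the Key Lemma. In Section \ref{chambers} we cut the auxiliary spheres in half, so that they do not affect the homotopy type. Section \ref{telescopes} is purely topological and is independent of Sections \ref{models}--\ref{chambers}. Theorem \ref{main} is proven in Section \ref{lifting}, and Section \ref{examples} gives examples.

\section{Notation, Conventions, and Background}\label{notation}

Manifolds are second countable, and $c$, $C$ denote positive constants.

\subsection{Warped Products}
Consider $g+\sum_a f_a^2g_a$, where $g$ is a metric on a base $M$, the \emph{radii} $f_a=e^{w_a}$ are functions on $M$, and $g_a$ is the metric of a $k_a$--dimensional fiber. The Ricci tensor is block diagonal. On the base and on the $a$th fiber it is
\begin{equation}\label{warp}
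\Ric_g-\sum_a k_a(\Hess w_a+dw_a^2)
\quad\text{and}\quad
\kappa_a-\Delta w_a-\sum_b k_b\langle dw_a,dw_b\rangle ,
\end{equation}
where $\kappa_a$ is the Ricci endomorphism of $f_a^2g_a$. Our fibers are homogeneous with $\kappa_a\geq 0$. For a unit sphere $\kappa_a=(k_a-1)/f_a^2$. To \emph{flatten} a fiber is to replace it by $\R^{k_a}$. This deletes $\kappa_a$ and changes nothing else in (\ref{warp}).

\subsection{Mirrors and Chambers}
A \emph{reflection} of a manifold $M$ is an involution whose fixed set, the \emph{mirror}, is a hypersurface that cuts $M$ into two interchanged halves. Our manifolds carry finitely many commuting reflections, each preserving the halves of the others. Choose one half for each. Their intersection is the \emph{chamber} $M^+$, and there is a folding map $M\to M^+$. We round corners without comment. An \emph{intersection of mirrors} is allowed to be $M$ itself. Each auxiliary sphere carries the reflection in its last coordinate, so its chamber is a disk.

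\subsection{Drilling}
Let $K\subset M$ be a properly embedded submanifold with a tubular neighborhood and normal sphere bundle $SK$. For a given $k$ we set
\[
M^K=\big((M\setminus K)\times S^k\big)\cup\big(SK\times \operatorname{int}D^{k+1}\big),
\]
where $(t\theta,\omega)$ is identified with $(\theta,t\omega)$ for $0<t<1$. We always assume that $K$ and its tubular neighborhood are invariant under the reflections and that $K$ is transverse to each intersection of mirrors. Then $M^K$ has one more reflection than $M$, and
\begin{equation}\label{chamber}
(M^K)^+\cong (M^+\setminus\text{open tube about }K)\times D^k .
\end{equation}

\section{Model Metrics}\label{models}

Fix $n\geq2$ and $C_0$. In this section we study metrics
\begin{equation}\label{ansatz}
g_Y+f^2g_{S^l}+\sum_a e^{-2B_au}g_{\R^{k_a}},\qquad f^2=\mathrm{const}\cdot e^{u},
\end{equation}
where $u$ is a function on an $(n+1)$--manifold $Y$, $B_a>0$, and $\sum k_a(B_a+B_a^2)\leq C_0$. \emph{We assume that $l$ is large in terms of $n$ and $C_0$.} By (\ref{warp}), the Ricci tensor on $Y$, on $\R^{k_a}$, and on $S^l$ is
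\begin{equation}\label{ric}
\Ric_Y-\Lambda\Hess u-\Lambda_2\,du^2,\qquad B_a\mathcal D,\qquad \kappa-\tfrac12\mathcal D ,
\end{equation}
where $\Lambda=\frac l2+O(1)$, $\Lambda_2=\frac l4+O(1)$, and $\mathcal D=\Delta u+\Lambda|du|^2$.

To accommodate mirrors, \emph{every estimate of this section is also asserted, for the same functions, after any of the following changes}: lowering $l$ by one, lowering some of the $k_a$, and, if $n\geq5$, replacing $Y$ by its mirror. The form of (\ref{ric}) is unaffected. We write $n'+1$ for the resulting dimension of $Y$.

\subsection{Conformal Change Around a Finite Set}

\begin{lemma}\label{block}
There is an $\varepsilon=\varepsilon(n)\in(0,1)$ with the following property. Let $\mathcal O\subset\R^n\times\{0\}$ be finite and non-empty, let $w_0\in\{0,1\}$, and on $Y=\R^{n+1}\setminus\mathcal O$ set
\[
w=w_0+\sum_{o\in\mathcal O}|y-o|^{-1/2},\qquad g_Y=w^{2\varepsilon}g_{\eu},\qquad
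u=\mathrm{const}-\frac{2(n-1)\varepsilon}{l}\log w .
\]
Put $\Sigma=w^{-1}\sum_o|y-o|^{-5/2}$. Then the Ricci curvature of (\ref{ansatz}) is at least $cw^{-2\varepsilon}\Sigma$ on $Y$ and on the flat fibers, and at least $\kappa-Cw^{-2\varepsilon}\Sigma$ on $S^l$.
\end{lemma}

\begin{proof}
Let $v=\varepsilon\log w$, and take Euclidean derivatives. We have $-\Delta w=\frac12(n'-\frac32)w\Sigma$ and $\|\Hess w\|\leq\frac34w\Sigma$. By the Cauchy--Schwarz inequality, $|dw|^2\leq\frac14w^2\Sigma$. Hence
\[
-\Delta v\geq\tfrac{\varepsilon}{2}(n'-\tfrac32)\Sigma,\qquad \|\Hess v\|\leq\varepsilon\Sigma,\qquad |dv|^2\leq\varepsilon^2\Sigma .
\]
Set $\mu=2(n-1)\Lambda/l=n-1+O(1/l)$. The formulas for a conformal change turn the first tensor in (\ref{ric}) into
\[
-(\Delta v)g_{\eu}+(\mu-n'+1)\Hess v+O(|dv|^2),
\]
with an implied constant that depends only on $n$. This is at least
\[
\varepsilon\Sigma\left(\tfrac12(n'-\tfrac32)-(n-n')-O(1/l)-O(\varepsilon)\right)g_{\eu},
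\]
and the first two terms in the bracket add up to at least $\frac14$. Finally,
$\mathcal D=\frac{2(n-1)}{l}e^{-2v}(-\Delta v+O(|dv|^2))$ is positive and comparable to $w^{-2\varepsilon}\Sigma$.
\end{proof}

Suppose $w_0=0$. Near each $o$, and near infinity, $w$ is asymptotic with its derivatives to a multiple of the $-\frac12$ power of the radius. The inequalities of Lemma \ref{block} are strict and scale invariant. So they survive when we use radial cutoffs to make $w$ equal to this multiple very near each $o$ and very near infinity. In these regions
\begin{equation}\label{wide}
g_Y=dr^2+(1-\tfrac\varepsilon2)^2r^2g_{S^n},\qquad u=\mathrm{const}+\alpha_0\log r,\qquad
\alpha_0=\frac{(n-1)\varepsilon}{l(1-\varepsilon/2)} .
\end{equation}
We call (\ref{wide}) the \emph{wide cone}. Cutting along spheres in these regions leaves a ball with $|\mathcal O|$ holes, which we call a \emph{block}. It is invariant under the orthogonal maps that preserve $\mathcal O$. Over a rescaled block, (\ref{ansatz}) has $\Ric>0$ provided $f$ is small compared to the scale.

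\subsection{Necks and Caps}

Now let $g_Y=dr^2+b(r)^2g_{S^n}$ and $u=u(r)$. A dot denotes the derivative in $\tau=\log r$. Set $P=\dot b/b$, $\alpha=\dot u$, and $H=n'P+\Lambda\alpha$. The eigenvalues of $r^2\Ric$ on $\partial_r$, $S^n$, $\R^{k_a}$, and $S^l$ are
\begin{equation}\label{neck}
\begin{gathered}
n'P(1-P)+\Lambda\alpha-\Lambda_2\alpha^2-\dot H,\qquad (n'-1)\frac{r^2}{b^2}-P(H-1)-\dot P,\\
B_a\big(\alpha(H-1)+\dot\alpha\big),\qquad r^2\kappa-\tfrac12\big(\alpha(H-1)+\dot\alpha\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{necks}
For small $\eta>0$, the following hold wherever $f/r\leq\eta$.
\begin{enumerate}
\item If $\alpha=1$, $-C_0\leq P\leq2$, $|\dot P|\leq1$, and $b/r\leq\eta$, then $\Ric\geq c/r^2$. We call this a \emph{standard neck}.
\item The standard neck with $b=\eta r$ can be joined to the wide cone, in either order, over a $\tau$--interval of fixed length, keeping $\Ric\geq c/r^2$ and $0<\alpha\leq 1$.
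\end{enumerate}
\end{lemma}

\begin{proof}
In Part 1, the first and third expressions in (\ref{neck}) are positive because $l$ is large, and the others because $\eta$ is small. For Part 2, note that all four are positive if $\alpha$ and $b/r$ are constant and either $b/r=\eta$ and $\alpha\in[\alpha_0,1]$, or $\alpha=\alpha_0$ and $b/r\in[\eta,1-\frac\varepsilon2]$. In the second case this follows by comparison with the wide cone. Now traverse this compact path of constants slowly.
\end{proof}

\begin{lemma}\label{cap}
There is a smooth metric of the form (\ref{ansatz}) on $S^n\times\R^{l+1}\times\prod\R^{k_a}$ that has $\Ric>0$ and is a standard neck for large $r$.
\end{lemma}

\begin{proof}
Following \cite{Wei}, take $b=1$, $f=r(1+r^2)^{-1/4}$, and $u=\mathrm{const}+\frac12\log(1+r^2)$; near $r=0$ we drop the relation between $f$ and $u$. Each of $-f''/f$, $u'f'/f$, and $(1-f'^2)/f^2$ is at least $\frac1{4(1+r^2)}$, while $|u''|$, $u'^2$, and $u'f'/f$ are at most $\frac1{1+r^2}$. By (\ref{warp}), the Ricci curvature is $n'-1$ on $S^n$ and at least $(\frac l4-O(1))/(1+r^2)$ in the other directions. Since $\log f-\frac12\log r$ and $u-\log r$ tend to constants, with all their $\tau$--derivatives, we can make them constant for large $r$.
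\end{proof}

\begin{corollary}\label{model}
For each $q\geq3$ there is a $k=k(q)$ with the following property. For every $p_0$ there are a smooth positive function $a(s)$ and a smooth metric
\[
h=\zeta(s)^2ds^2+b(s)^2g_{S^{q-1}}+f(s)^2g_{S^k}
\]
on $S^{q-1}\times\R^{k+1}$, where $s$ is the norm on $\R^{k+1}$, such that:
\begin{enumerate}
\item As $s\to\infty$, the functions $a$, $\zeta$, $b/s$, and $f$ are $1+O(s^{-1/2})$, and their $j$th derivatives are $O(s^{-j-1/2})$.
\item For $p\leq p_0$, the metric $h+a^2g_{\R^p}$ has $\Ric\geq c(1+s)^{-5/2}$, and $\Ric\geq c$ along $S^k$. The same holds on its mirror.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $n=q-1$, $C_0=2$, $k=l$, and one flat fiber $\R^{p_0}$ with $B=1/p_0$. Begin with Lemma \ref{cap}. Use a standard neck with $0\leq P\leq 2$ to reach $b=\eta r$, and continue until $f/r$ is very small. Pass to the wide cone. Then attach the metric of Lemma \ref{block} with $w=1+|y|^{-1/2}$, cut off near $y=0$ only. Rescale so that $f$ and $a$ tend to $1$, and choose the parameter $s$ to be the rescaled Euclidean radius near infinity.
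\end{proof}

\section{Drilling Along a Submanifold}\label{drilling}

\subsection{Moderate Metrics}
In this section the base $M$ carries a \emph{reference metric} and a function $\rho\geq\rho_0$. We assume that $\rho$ bounds the curvature of the reference metric, the reciprocal of its injectivity radius, and $d\log\rho$. Here and below, a bound on a tensor or a map includes a fixed large number of its derivatives. Each lemma of this section loses a bounded number of derivatives, and we will use them a bounded number of times.

A tensor or a map is \emph{moderate with exponent $A$} if it is bounded by $\rho^A$ with respect to the reference metric. For a metric, a positive function, or a diffeomorphism we require this of the inverse as well. The constant $\rho_0$ is taken large in terms of the exponents and all the dimensions, so that multiplicative constants can be absorbed into a power of $\rho$.

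On a ball whose radius is a suitable negative power of $\rho$, the function $\rho$ changes by less than a factor $2$, and moderate data become bounded after rescaling. Consequently, algebraic operations, composition, the inverse function theorem, and the normal exponential map on a tube of such a radius all preserve moderateness. \emph{The new exponents depend only on the old exponents.}

The \emph{reduced Ricci tensor} of a warped product is obtained from (\ref{warp}) by replacing $\kappa_a$ with $\min\{\kappa_a,\rho_0\}$ for spheres, and with $0$ for other fibers. It is a lower bound for $\Ric$.

\begin{definitionnonum}
A reflection invariant warped product is \emph{$A$--admissible} if the base metric and the forms $d\log f_a$ are moderate with exponent $A$, and the reduced Ricci tensor of every intersection of mirrors is at least $\rho^{-A}$.
\end{definitionnonum}

The radii themselves are not required to be moderate. This lets us choose them after $A$ is known. We say that a fiber has \emph{order $B$} if $\rho^{-B-1}\leq f_a\leq\rho^{-B+1}$.

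\subsection{The Key Lemma}

\begin{keylemma}\label{key}
Consider an $A$--admissible warped product over $M$. Let $K\subset M$ have codimension $q\geq3$ and a tubular neighborhood that is moderate with exponent $A$. Suppose one fiber is $S^{k(q)}$ and has order $B\geq B(A)$.

Then $M^K$ is the base of an $A'$--admissible warped product with the remaining fibers, where $A'=A'(A,B)$. Their radii change by bounded factors. The construction is local, with range at most $\rho^{-3}$ in the reference metric, and it commutes with all local symmetries of the data.
\end{keylemma}

The reference metric on $M^K$ is any metric that is moderate in the two charts defining $M^K$.

\begin{proof}
Throughout, $R$ denotes powers of $\rho$ whose exponents depend only on $A$.

\smallskip
\noindent\emph{The metric.} Flatten all fibers other than $S^k$, and let $G$ be the metric of the total space. Let $\bar K$ be the product of $K$ with the flattened fibers, and $g_{\bar K}$ its induced metric. Let $\delta$ be the restriction to $K$ of the radius of $S^k$. Thus $d\log\delta$ is bounded by $R$, and for large $B$, the product $R\delta^{1/10}$ is less than any given negative power of $\rho$.

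Use the normal exponential map of the base metric to get polar coordinates $(\theta,t)$ about $K$, and set $s=t/\delta$. Let $|D\theta|^2$ be the metric of the unit normal spheres, extended by the normal connection. Apply Corollary \ref{model} with $p_0$ equal to the total dimension, and put
\begin{align*}
G_0&=g_{\bar K}+\delta^2\left(ds^2+s^2|D\theta|^2+g_{S^k}\right),\\
G_1&=a^2g_{\bar K}+\delta^2\left(\zeta^2ds^2+b^2|D\theta|^2+f^2g_{S^k}\right).
\end{align*}
Let $\chi$ be a cutoff function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Our new metric is
\begin{equation}\label{new}
G'=G_0+\chi(s)\,(G-G_0)+\big(1-\chi(t\delta^{-1/10})\big)(G_1-G_0).
\end{equation}
It equals $G$ for $t\geq2\delta^{1/10}$. It equals $G_1$ for $s\leq1$, and so closes up smoothly on $SK\times\R^{k+1}$. It is a warped product with respect to the remaining fibers. Their radii are multiplied by factors that are bounded above and below and are $1+O(s^{-1/2})$.

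\smallskip
\noindent\emph{The curvature.} Fix a point. Use normal coordinates on $\bar K$ at its foot point, together with a radially parallel normal frame. By \emph{the model} we mean the metric of Corollary \ref{model}, scaled by the value of $\delta$ at the foot point.

Where $s\leq2$, the metric $G'$ is $O(R\delta)$--close to the model in $C^2$ at scale $\delta$. So $\Ric(G')\geq c\delta^{-2}$ there.

Where $s\geq2$, flatten $S^k$ too, and measure $C^2$--norms at scale $t$. Then $G=G_{\eu}+e$ with $|e|\leq Rt$, and the model is $G_{\eu}+e_1$ with $|e_1|\leq Cs^{-1/2}$. On a ball of radius $t/2$, the metric $g_{\bar K}$, the connection, and $\log\delta$ differ from their values at the foot point by $O(Rt)$. So by Part 1 of Corollary \ref{model},
\[
G_1-G_0=e_1+O(Rt\,s^{-1/2}).
\]
The Ricci tensor is a smooth function of the $2$--jet of the metric. The expression $\Ric(G_{\eu}+e+e_1)-\Ric(G_{\eu}+e)-\Ric(G_{\eu}+e_1)$ vanishes if $e=0$ or $e_1=0$, and hence is $O(|e||e_1|t^{-2})$. For $t\leq\delta^{1/10}$ it follows that
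\begin{equation}\label{bilinear}
\Ric(G')=\Ric(G)+\Ric(\text{model})+O(Rt)\,s^{-1/2}t^{-2}.
\end{equation}
Orthogonally to $S^k$, the model contributes at least $c\delta^{-2}s^{-5/2}=cs^{-1/2}t^{-2}$. This absorbs the error in (\ref{bilinear}). It also absorbs the change in the terms $\min\{\kappa_a,\rho_0\}$, which is $O(\rho_0s^{-1/2})$. So in these directions the reduced Ricci tensor is at least $c\rho^{-A}$. Along $S^k$ we restore the intrinsic curvature. The model then contributes at least $c\delta^{-2}$, and all other terms are $O(R+Rt\delta^{-2})$.

Finally, where $\delta^{1/10}\leq t\leq2\delta^{1/10}$, the reduced Ricci tensors of $G'$ and $G$ differ by $O(s^{-1/2}t^{-2})=O(\delta^{1/4})$, which is much smaller than $\rho^{-A}$.

An intersection of mirrors is totally geodesic and meets $K$ orthogonally. The restriction of $G'$ to it is given by (\ref{new}), with a smaller $\bar K$ and possibly with $S^{k-1}$ in place of $S^k$. Corollary \ref{model} covers these cases, so the same estimates apply.

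\smallskip
\noindent\emph{The identification with $M^K$.} The polar coordinates of the given tubular neighborhood are $(\theta_0(\theta,t),\mu(\theta,t)t)$. Here $\theta_0$ and $\mu>0$ are smooth up to $t=0$ and moderate, and $\theta_0(\cdot,0)$ is a moderate diffeomorphism. Replace this transition map by
\[
(\theta,t)\longmapsto\big(\theta_0(\theta,\chi(s)t),\ \mu(\theta,\chi(s)t)\,t\big).
\]
Nothing changes for $s\geq2$. After composition with the inverse of $(\theta,t)\mapsto(\theta_0(\theta,0),\mu(\theta,0)t)$, the Jacobian on $\{s\leq2\}$ is
\[
\begin{pmatrix}I+O(R\delta)&O(R)\\ O(R\delta)&1+O(R\delta)\end{pmatrix}.
\]
So the new map is a moderate diffeomorphism. For $s\leq1$ it induces the smooth map $(\theta,y)\mapsto(\theta_0(\theta,0),\mu(\theta,0)\delta y)$ on $SK\times\R^{k+1}$. It therefore carries $G'$ to a smooth warped product over $M^K$. All derivatives involved are bounded by powers of $R/\delta$, which gives $A'$.
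\end{proof}

\subsection{Bundles}

\begin{lemma}\label{bundle}
Consider an $A$--admissible warped product over $M$ with a fiber $\Phi$ of order $B\geq B(A)$. Let $M'\to M$ be a bundle with fiber $\Phi$ and isometric structure group, with a reflection invariant connection that is moderate with exponent $A$. Replace the warped metric on $M\times\Phi$ by the connection metric on $M'$ with the same radius. Then $M'$ is the base of an $A'(A,B)$--admissible warped product with the remaining fibers.

For the lower Ricci bounds alone, it suffices that the radius of $\Phi$ be at most $\rho^{-B+1}$.
\end{lemma}

\begin{proof}
Let $f$ be the radius of $\Phi$ and $\Omega$ the curvature of the connection. By the Gray--O'Neill formulas \cite[Chapter 9]{Bes}, the Ricci tensors of the twisted and untwisted total spaces differ, in corresponding orthonormal frames, by at most
\[
Cf\Big(|\nabla\Omega|+|\Omega|\sum_a|d\log f_a|\Big)+Cf^2|\Omega|^2 .
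\]
For large $B$ this is less than $\frac12\rho^{-A}$. The same applies to each intersection of mirrors. The new base metric is moderate because $f$ is.
\end{proof}

\section{Passing to a Chamber}\label{chambers}

The next result combines a conformal change in the style of Ehrlich \cite{Ehr} with an interpolation between metrics that have the same $1$--jet, cf. \cite{GY}, \cite{Per}.

\begin{proposition}\label{halving}
Let $M$ have a complete, reflection invariant metric for which every intersection of mirrors has $\Ric>0$. Then the interior of $M^+$ has a complete metric with $\Ric>0$.
\end{proposition}

\begin{proof}
Let $Q$ be one of the mirrors and $M_1$ the chosen half that it bounds. The interior of $M_1$ is equivariantly diffeomorphic to $M_1\cup_Q(Q\times[0,\infty))$. By induction it is enough to give this manifold a metric that satisfies the hypothesis for the other reflections. We make all choices invariant under these. We write the estimates for $M$. They are identical for the finitely many intersections of the other mirrors, and we choose the parameters to suit all of them.

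Cover $Q$ by a locally finite family of precompact sets $\{\psi_i>0\}$, where $0$ is a regular value of $\psi_i$. By invariance, it is also a regular value on each intersection of mirrors. Let $\chi_i$ be $e^{-1/\psi_i}$ on $\{\psi_i>0\}$ and $0$ elsewhere. Near the boundary of its support $\Delta\chi_i\geq0$, so $\lambda_i^2\chi_i+\Delta\chi_i\geq\chi_i$ for some large $\lambda_i$. Also $|d\chi_i|^2\leq C_i\chi_i$. On $Q\times[-1,\infty)$ set
\[
\varphi=-\sum_i\epsilon_i\chi_ie^{-\lambda_it},\qquad g_2=e^{2\varphi}(g_Q+dt^2).
\]
With $D=\dim M$ we have
\[
\Ric(g_2)=\Ric_Q-(D-2)\Hess\varphi-(\Delta\varphi)(g_Q+dt^2)+O(|d\varphi|^2).
\]
Write $o(1)$ for quantities that tend to $0$ with the $\epsilon_i$, uniformly in $t$ and locally uniformly on $Q$. By the Cauchy--Schwarz inequality, $|d\varphi|^2+|d\partial_t\varphi|^2=o(1)|\varphi|$. So the $tt$--entry of $\Ric(g_2)$ is at least $(1-o(1))|\varphi|$, the mixed entries are $o(1)|\varphi|^{1/2}$, and the tangential block is $\Ric_Q+o(1)$. Thus $\Ric(g_2)>0$ if the $\epsilon_i>0$ are small.

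Use Fermi coordinates to identify a neighborhood of $Q$ in $M$ with one in $Q\times\R$, so that $M_1$ corresponds to $t\leq0$. Cut off each summand of $\varphi$ away from $Q$ to get a function $\hat\varphi$ on $M$. For small $\epsilon_i$, the metric $g_1=e^{2\hat\varphi}g$ has $\Ric>0$. Since $Q$ is totally geodesic, $g_1$ and $g_2$ have the same $1$--jet along $Q$.

For a small positive function $\delta$ on $Q$, let $\vartheta=\chi(\log|t|/\log\delta)$, with $\chi$ as in (\ref{new}). So $\vartheta=0$ for $|t|\geq\delta$ and $\vartheta=1$ for $|t|\leq\delta^2$. As $\delta\to0$ in $C^2$, both $|t||d\vartheta|$ and $t^2|\Hess\vartheta|$ tend to $0$, locally uniformly on $Q$. Hence so does
\[
\Ric\big((1-\vartheta)g_1+\vartheta g_2\big)-(1-\vartheta)\Ric(g_1)-\vartheta\Ric(g_2).
\]
Take $\delta$ small in the fine $C^2$--topology. Use the interpolated metric on $M_1$ and $g_2$ on $Q\times[0,\infty)$. The result has $\Ric>0$. It is complete, since it is within a bounded factor of $g\cup(g_Q+dt^2)$.
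\end{proof}

\section{Telescopes}\label{telescopes}

From now on $\Gamma=\pi_1(U)$ has a nilpotent normal subgroup $N$ of rank $e$, with finite quotient $F$. In this section, \emph{bounded} means bounded in terms of $\dim U$, $|F|$, $e$, and the class of $N$. We set $d_0=\max\{\dim U,3\}$.

\subsection{Exhausting the Group and the Manifold}

Refining the upper central series of $N$ by torsion subgroups gives a series $1=Z^0\subset\dots\subset Z^m=N$ of normal subgroups of $\Gamma$, with $m$ bounded. Each $Z^{j+1}/Z^j$ is central in $N/Z^j$ and is either torsion or torsion free.

\begin{lemma}\label{chain}
The group $\Gamma$ is the union of finitely generated subgroups $\Gamma_1\subseteq\Gamma_2\subseteq\cdots$ with the following properties. The group $\Gamma_1$ maps onto $F$, and $\Gamma_1\cap Z^{j+1}$ spans $(Z^{j+1}/Z^j)\otimes\Q$ for all $j$. The group $N_i=N\cap\Gamma_i$ is normal in $\Gamma_{i+1}$, and $N_{i+1}/N_i$ is a finite elementary abelian group.
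\end{lemma}

\begin{proof}
A suitable $\Gamma_1$ exists because the rank is finite. Subgroups of finitely generated virtually nilpotent groups are finitely generated. So, looking at one factor $Z^{j+1}/Z^j$ at a time, we see that $\Gamma_1$ has finite index in every finitely generated group $\Gamma''\supset\Gamma_1$. It remains to refine an inclusion $\Gamma'\subsetneq\Gamma''$ of two such groups. Let $N'$ and $N''$ be their intersections with $N$. The normalizer of $N'$ in $N''$, modulo $N'$, is a non-trivial finite nilpotent group. Let $N^*/N'$ be a non-trivial characteristic elementary abelian subgroup of it. Insert $\Gamma'N^*$, and repeat.
\end{proof}

\begin{lemma}\label{complexes}
There are finite complexes $X_1\subseteq X_2\subseteq\cdots$ of dimension at most $d_0$, with $\pi_1(X_i)=\Gamma_i$, whose mapping telescope is homotopy equivalent to $U$.
\end{lemma}

\begin{proof}
Choose nested finite presentation complexes $P_i$ for the $\Gamma_i$, and a map $\bigcup P_i\to U$ that induces the identity on $\Gamma$. In its mapping cylinder, trade the $0$-- and $1$--cells outside of $\bigcup P_i$ for $2$-- and $3$--cells \cite[\S7]{Coh}. The result is a countable complex of dimension at most $d_0$. Exhaust it by finite subcomplexes $X_i$ that meet $\bigcup P_j$ in $P_i$. The map $\pi_1(P_i)\to\pi_1(X_i)$ is onto. It is injective because $\pi_1(P_i)\to\Gamma$ is.
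\end{proof}

\begin{lemma}\label{reps}
There is a bounded $n\geq5$ such that each $\Gamma_{i+1}$ has an $n$--dimensional orthogonal representation $V_i$ with the following properties. Some $v_i\in V_i$ has stabilizer $\Gamma_i$. Every flat bundle associated to $V_i$ over a finite complex of dimension at most $d_0$ is trivial as a vector bundle.
\end{lemma}

\begin{proof}
Write $d=d_0$. Let $\mathcal L$ be a complex line bundle over a finite $d$--complex with $\mathcal L^p=1$, $p$ prime. In K-theory $\sigma=\mathcal L-1$ satisfies $\sigma^d=0$ and $(1+\sigma)^p=1$. So $p\sigma$ is a multiple of $\sigma^2$, and $p^d\sigma=0$.

If $p>d$, then $(1+\sigma)^p-1$ is $p\sigma$ times a unit, so $p\sigma=0$. In this case the Chevalley--Warning theorem gives a non-zero solution $(a_1,\dots,a_{d^2})$ modulo $p$ of the equations $\sum_j\binom{a_j}{h}=0$, $1\leq h<d$. Then $\sum_j(\mathcal L^{a_j}-1)=0$.

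Thus for every $p$, the group $\Z/p$ has a faithful unitary representation of dimension at most $d^d$ whose flat bundles over $d$--complexes are stably trivial. Adding at most $e$ of these gives such a representation $W$ of $N_{i+1}/N_i$. Choose $w\in W$ with stabilizer $N_i$.

Induce $W$ from $N_{i+1}$ to $\Gamma_{i+1}$. The vector $v_i=\sum_{\gamma\in\Gamma_i/N_i}\gamma w$ has stabilizer $\Gamma_i$. A flat bundle of the induced representation is the direct image of a stably trivial bundle under an $F$--cover. So it is stably a multiple of the bundle $\mathcal R$ of the regular representation of $F$. The class $x=\mathcal R-|F|$ satisfies $x^2=-|F|x$ and $x^d=0$, and therefore $|F|^dx=0$. Take $|F|^d$ copies of the induced representation, and add trivial summands to reach a common real dimension $n>d+1$. A stably trivial bundle of this rank is trivial.
\end{proof}

\subsection{Telescopes and Moves}

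\begin{definitionnonum}
A \emph{telescope} $E$ is a sequence of manifolds $E_i$ with collared boundaries $\partial E_i=L_i\sqcup L_{i+1}$, together with a cocompact action of $\Gamma_i$ on $E_i$ and a family of reflections that commute with it. On $L_{i+1}$, the action of $\Gamma_i$ coming from $E_i$ is the restriction of the action of $\Gamma_{i+1}$ coming from $E_{i+1}$, and the reflections agree.
\end{definitionnonum}

All data on a telescope are required to be invariant, to be products on the collars, and to agree on $L_{i+1}$. The \emph{trivial telescope} has $E_i=[0,1]$ with the trivial action. We use two kinds of moves. A \emph{drilling move} replaces each $E_i$ by $E_i^{K_i}$, where the submanifolds $K_i$, possibly empty, have a common codimension $q\geq3$, and $k=k(q)$. A \emph{bundle move} replaces each $E_i$ by the total space of an equivariant bundle with isometric structure group, whose fiber does not depend on $i$. Our bundles will be pulled back from the chambers by the folding maps and then smoothed.

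Let $\bar\Gamma$ be a quotient of $\Gamma$, and $\bar\Gamma_i$ the image of $\Gamma_i$. We call $E$ \emph{$d$--connected for $\bar\Gamma$} if each $\Gamma_i$ acts through a free proper action of $\bar\Gamma_i$, and the chambers $E_i^+$ and $L_i^+$ are $d$--connected.

A \emph{$d$--dimensional sequence for $\bar\Gamma$} consists of simply connected complexes $\tilde X_i$ of dimension at most $d$, with free cocompact $\bar\Gamma_i$--actions, and $\bar\Gamma_i$--maps $\tilde X_i\to\tilde X_{i+1}$. A telescope \emph{realizes} the sequence if there are equivariant homotopy equivalences $\tilde X_i\to L_i^+$ that extend to equivariant homotopy equivalences from the mapping cylinders to the $E_i^+$.

\begin{lemma}\label{realize}
Let $E$ be $d$--connected for $\bar\Gamma$, where $d\geq2$, and suppose $D=\dim E_i\geq2d+7$. Then any $d$--dimensional sequence for $\bar\Gamma$ is realized by a telescope obtained from $E$ by at most $2D$ drilling moves of codimension at most $D$.
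\end{lemma}

\begin{proof}
By obstruction theory there are equivariant maps $\tilde X_i\to L_i^+$, and they extend over the mapping cylinders. We work in the compact quotients. Using simplicial models and general position, we make all these maps embeddings that avoid the mirrors and are products on the collars.

We use Wall's theorem that a compact cobordism of dimension at least $6$ which is $2$--connected relative to one end is built on that end from handles of index at least $3$ \cite{Wall}. The quotient of $L_i^+$ is $2$--connected relative to a regular neighborhood of the quotient of $\tilde X_i$. Since this complex has codimension at least $4$, Wall's theorem applies to the complement of the neighborhood. So the quotient of $L_i^+$ is obtained from the neighborhood by attaching handles of index at least $3$. Fix such a decomposition for each $i$.

Now let $W=E_i^+/\bar\Gamma_i$. Both ends of $W$ have handle decompositions; the one on $L_{i+1}^+/\bar\Gamma_i$ is lifted from $L_{i+1}^+/\bar\Gamma_{i+1}$. Let $V$ be a regular neighborhood of the mapping cylinder that extends the neighborhoods in the ends. Let $V'$ be the union of $V$ with the two collars. By van Kampen's theorem $\pi_1(V')=\pi_1(W)$, and $\pi_2(W)=0$. As before, $W$ is obtained from $V'$ by attaching handles of index at least $3$, away from the ends.

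Remove tubes about the cocores of these handles, one index at a time, in decreasing order. This leaves $V'$. Next, $V'$ is the union of $V$ and the products of the handles of the ends with the collar intervals. Remove tubes about the products of their cocores with these intervals, again in decreasing order. This leaves $V$. In each of these at most $2D$ steps we have removed a neat submanifold whose codimension is the index, compatibly for all $i$.

By (\ref{chamber}), each step is effected by a drilling move, up to a disk factor. We multiply all later submanifolds by this disk. Before each move we isotope the submanifold, first in the ends and then relative to the collars, so that it is transverse to the faces and corners of the chamber and a product near them. Its images under the reflections then form a smooth invariant submanifold. The final chambers are products of $V$ with a disk.
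\end{proof}

\begin{lemma}\label{extension}
Let $E$ be $(d+1)$--connected for $\bar\Gamma=\Gamma/Z^{j+1}$, with $d\geq2$ and $\dim E_i\geq2d+9$. Then at most $2\dim E_i$ drilling moves, followed by a bundle move with flat fiber of bounded dimension, produce a telescope that is $d$--connected for $\Gamma'=\Gamma/Z^j$.
\end{lemma}

\begin{proof}
The group $Z=Z^{j+1}/Z^j$ is an $F$--module. We embed it equivariantly in a connected abelian Lie group $T$. If $Z$ is torsion free, let $T=Z\otimes\R$. If it is torsion, it embeds in $(\R/\Z)^e$, and we let $T$ be the group of maps $F\to(\R/\Z)^e$. Give $T$ an $F$--invariant flat metric. In both cases $Z_i=Z\cap\Gamma_i'$ is discrete and cocompact in $T$.

The Lie groups
\[
\hat\Gamma_i=(T\rtimes\Gamma_i')/\{(z^{-1},z):z\in Z_i\}
\]
form an increasing chain. Each has identity component $T$ and component group $\bar\Gamma_i$, and contains $\Gamma_i'$ as a cocompact lattice. Both $BT$ and $B\bar\Gamma_i$ have models with finite skeleta, so $B\hat\Gamma_i$ does too. Let $\mathcal E_i$ be the universal principal bundle over its $(d+1)$--skeleton. It is $d$--connected, so there are $\hat\Gamma_i$--maps $\mathcal E_i\to\mathcal E_{i+1}$.

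Use Lemma \ref{realize} to realize the sequence $\mathcal E_i/T$. The $\mathcal E_i$ and their mapping cylinders then define equivariant principal $T$--bundles over the chambers. The corresponding bundle move gives chambers that are homotopy equivalent to $\mathcal E_i$ and $\mathcal E_{i+1}$, with free, proper, cocompact actions of $\Gamma_i'$.
\end{proof}

\begin{proposition}\label{tower}
A telescope that realizes the universal covers of the complexes in Lemma \ref{complexes} can be obtained from the trivial telescope by a bounded number of moves with fibers of bounded dimension.
\end{proposition}

\begin{proof}
The group $F$ acts freely and isometrically on a $(d_0+m)$--connected complex Stiefel manifold of large, but bounded, dimension. The first move is the product with this manifold. Apply Lemma \ref{extension} $m$ times, and then Lemma \ref{realize}.
\end{proof}

\section{Lifting Positive Ricci Curvature}\label{lifting}

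In this section we prove Theorem \ref{main}. Clearly (2) implies (3), and (3) implies (1) by the theorem of Kapovitch and Wilking quoted in the introduction. Assume (1).

\subsection{The Manifold}
Take the telescope of Proposition \ref{tower}. Perform one more bundle move, with the sphere bundle of $\xi\oplus\R$, where $\xi$ is a vector bundle of rank $d_0$ over $U$ that we will specify shortly. Call the result $E$.

Let $n$, $V_i$, and $v_i$ be as in Lemma \ref{reps}. Let $Y_i\subset V_i\oplus\R$ be a large ball with small balls about the points of the orbit $\Gamma_{i+1}v_i$ removed. Consider the \emph{pieces}
\begin{equation}\label{pieces}
L_1\times S^n\times D^{l+1},\qquad E_i\times S^n\times S^l,\qquad L_{i+1}\times Y_i\times S^l\qquad(i\geq1).
\end{equation}
Divide them by $\Gamma_1$, by $\Gamma_i$, and by the diagonal action of $\Gamma_{i+1}$, respectively. Apart from the factor $S^l$, the inner and outer boundaries of the third quotient are the flat bundles with fiber $S(V_i\oplus\R)$ over $L_{i+1}/\Gamma_i$ and $L_{i+1}/\Gamma_{i+1}$. The flat $V_i$--bundles are pulled back from the chambers, which are homotopy equivalent to finite $d_0$--complexes. By Lemma \ref{reps} they have reflection invariant orthonormal trivializations. Use these to glue the inner boundary to the quotient containing $E_i$, and the outer boundary to the quotient containing $E_{i+1}$. Close up the remaining end with the first piece. This gives a manifold $M$ with reflections.

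The chambers of $S^n$, $S^l$, $D^{l+1}$, and $Y_i$ are contractible. So $M^+$ is homotopy equivalent to the union of the $E_i^+/\Gamma_i$ and the mapping cylinders of the coverings $L_{i+1}^+/\Gamma_i\to L_{i+1}^+/\Gamma_{i+1}$. This is the mapping telescope of the $X_i$, so $M^+\simeq U$. Moreover, $M^+$ is the disk bundle of $\xi$ over the chamber that we would get without the last move. Every stable bundle over $U$ is represented in rank $d_0$. So, once $l$ is known, we can and do choose $\xi$ such that the homotopy equivalence $M^+\simeq U$ preserves the stable tangent bundles.

\subsection{The Constants}
Let $\Phi_1,\dots,\Phi_J$ be the fibers used by the moves, in order. Set $A_1=10$. Given $A_a$, choose $B_a$ as required by Key Lemma \ref{key} or Lemma \ref{bundle}, and let $A_{a+1}=A'(A_a,B_a)$. Let $B_*=B(A_{J+1})$ be as in Lemma \ref{bundle}. None of these numbers depends on $l$.

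Next choose $C_0\geq B_*+1$ with $\sum(\dim\Phi_a)(B_a+B_a^2)\leq C_0$, and then $l$ and $\eta$ as in Section \ref{models}. Note that $\dim M$ is bounded as claimed in Theorem \ref{main}.

Now fix $\xi$, the tubular neighborhoods and connections for all the moves, and invariant reference metrics on all the intermediate telescopes. Also fix a reflection invariant connection $\omega_i$ on the trivial $O(n)$--bundle over $E_i/\Gamma_i$ that agrees on the collars, under our trivializations, with the flat connections of the adjacent pieces. By cocompactness, there is a constant $c_i$ that bounds all of these data on the $i$th members of the telescopes, as well as the geometry of the block for the orbit $\Gamma_{i+1}v_i$. Finally, choose $\rho_0\geq c_1$ large in terms of the dimensions, the exponents, and the constants of Section \ref{models}.

\subsection{The Metric for the Trivial Telescope}
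We first put a metric of the form (\ref{ansatz}) on the pieces (\ref{pieces}) of the trivial telescope, with fibers $\Phi_a$ in place of $\R^{k_a}$. Set $\rho=e^u$, so that $\Phi_a$ has radius $\rho^{-B_a}$.

Begin with the cap of Lemma \ref{cap}, normalized by $\rho(0)=\rho_0$. Having arrived at a standard neck, we carry out the $i$th stage as follows.
\begin{enumerate}
\item Continue with $P=-B_*-1$ until $b\leq\rho^{-B_*}$ and $\rho\geq c_i$. The next $\tau$--interval of length $1$ is $E_i=[0,1]$.
\item Use $P=2$, and then $P=1$, to reach $b=\eta r$. Stay with $P=1$ for a long time.
\item Pass to the wide cone. Attach a rescaled block for the orbit $\Gamma_{i+1}v_i$ along its boundary sphere about $v_i$. From its outer sphere, pass back to a standard neck.
\end{enumerate}
The part between $E_i$ and $E_{i+1}$, together with the translates of the inner neck, is $Y_i$.

Along a standard neck $\rho/r$ is constant and $f/r\to0$. During Step 3, $\rho$, $f$, and the length scale change by factors that do not depend on the length of Step 2. So if Step 2 is long enough, then throughout Step 3 and the next standard neck, $f$ is as small as Section \ref{models} requires, $\rho\geq\max\{c_i,\rho_0\}$, and the length scale is at most $\rho^2$.

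On the necks we regard $S^n$ and $S^l$ as fibers and use $d\tau^2$ as the reference metric. On the blocks, $S^n$ belongs to the base, and we use the unscaled block as the reference. On the cap, $D^{l+1}$ is the base. By Section \ref{models}, the reduced Ricci tensor of every intersection of mirrors is at least $\rho^{-5}$. Thus in each of these descriptions the metric is $A_1$--admissible.

\subsection{Performing the Moves}
Extend the data of each move from the $E_i$ to the other pieces as products. By our choice of $\rho$, they are moderate with exponent $1$. Apply Key Lemma \ref{key} or Lemma \ref{bundle} to the moves in turn. The radii of the unused fibers change only by bounded factors, so $\Phi_a$ still has order $B_a$ when it is needed.

Both lemmas are local. Their formulas give the same result whether a warped sphere is counted as a fiber or as part of the base, so the three descriptions above remain consistent where they overlap. Both lemmas also preserve symmetries. We obtain metrics on the pieces (\ref{pieces}) that fit together smoothly. They are invariant under $\Gamma_i\times O(n+1)$ on $E_i\times S^n\times S^l$, and under $\Gamma_{i+1}$ on $L_{i+1}\times Y_i\times S^l$. Every intersection of mirrors has positive Ricci curvature.

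Pass to the quotients. Over $E_i/\Gamma_i$ the radius of $S^n$ is at most $\rho^{-B_*+1}$. So by Lemma \ref{bundle} we can twist $S^n$ by $\omega_i$ and keep the Ricci curvatures positive. Since $\omega_i$ is the appropriate flat connection on each collar, the metrics now fit together to a smooth metric on $M$.

This metric is complete. Indeed, bundle projections do not increase length, and (\ref{new}) is bounded below by a fixed multiple of the old base metric. So $M$ has a proper Lipschitz map to the union of the cap, the necks, and the quotients of the blocks, which is complete.

By Proposition \ref{halving}, the interior $M^\circ$ of $M^+$ has a complete metric with $\Ric>0$. So does $M^\circ\times\R^j$ for all $j\geq2$.

\subsection{The Diffeomorphism Type}
It remains to show that $M^\circ\times\R^j$ is diffeomorphic to $U\times\R^k$ when $j\geq\dim M+4$ and the dimensions agree. This is Mazur's theorem \cite{Maz}; we recall the argument because $U$ need not be compact. Each of the two manifolds is exhausted by compact regular neighborhoods of complexes of dimension at most $\dim M$. The homotopy equivalence between them is covered by an isomorphism of tangent bundles. By immersion theory and general position, its restriction to each such neighborhood determines an embedding, unique up to isotopy, and the same is true for its inverse. Going back and forth gives a sequence of embeddings in which each composite of two consecutive maps is isotopic to an inclusion. By isotopy extension we may assume that it is an inclusion. The union of the embeddings is the desired diffeomorphism. This proves Theorem \ref{main}. \qed

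\section{Examples}\label{examples}

\subsection{Fundamental Groups}
Theorem \ref{groups} applies to $\Q$ and to every subgroup of the group of unipotent upper triangular matrices over $\Q$ of a given size. It also applies to the direct sum, over all primes $p$, of the Heisenberg groups of order $p^3$. This is a torsion group of finite rank with no abelian subgroup of finite index.

\subsection{Homology}
Let $A_2,\dots,A_d$ be arbitrary countable abelian groups. Applying Theorem \ref{types} to a wedge of Moore spaces gives a complete, simply connected manifold with $\Ric>0$ whose reduced homology is $A_i$ in degree $i$ for $2\leq i\leq d$, and is zero otherwise. Its dimension depends only on $d$.

\subsection{Vector Bundles}
For each $n$ there is a single $k$ such that $B\times\R^k$ has a complete metric with $\Ric>0$ for every simply connected $n$--manifold $B$. No bound on the Betti numbers or on the $\hat A$--genus of $B$ is needed. More generally, let $B$ be any closed connected manifold and $\xi$ a vector bundle over $B$. Finitely generated virtually nilpotent groups have finite rank. So, applying Theorem \ref{main} to the total space of $\xi$, we find that the total space of $\xi\oplus\R^k$ has a complete metric with $\Ric>0$ for large $k$ if and only if $\pi_1(B)$ is virtually nilpotent.

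\end{document}
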